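\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prob}[thm]{Problem}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\newtheorem{quest}[thm]{Question}
\numberwithin{equation}{section}
\renewcommand\thesubsection{\thesection.\Alph{subsection}}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\sph}{\mathbb S}
\newcommand{\Rr}{\mathcal R}
\newcommand{\Cc}{\mathcal C}
\newcommand{\Int}{\operatorname{Int}}
\newcommand{\Reg}{\operatorname{Reg}}

\begin{document}

\title[On smooth and algebraic complete intersections]{On smooth and algebraic complete intersections in Euclidean spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Seifert proved in 1936 that a compact submanifold of $\R^n$ with trivial normal bundle can be approximated by a union of connected components of an algebraic complete intersection. We determine when the remaining components can be suppressed: \emph{a compact submanifold of $\R^n$ can be approximated by algebraic complete intersections if and only if it is a smooth complete intersection}. There is no restriction on the dimension or the codimension, and the ambient space is not enlarged. If the submanifold is already a nonsingular algebraic set, it does not have to be moved. More generally, an ideal of regular functions on $\R^n$ with compact zero set needs exactly as many generators as its extension to the ring of smooth functions. Both results rest on the fact that every homotopy class of maps $\sph^{n-1}\to\sph^{k-1}$ is induced by a polynomial map $\R^n\to\R^k$ with compact zero set. It follows also that every proper map $\R^n\to\R^k$ is properly homotopic to a polynomial map. In the Appendix we show that the result on generators fails without compactness.
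\end{abstract}
\maketitle

\section{Introduction}\label{s1}

A submanifold $M\subset\R^n$ of codimension $k\geq1$ is a \emph{smooth complete intersection} if $M=f^{-1}(0)$ for some smooth map $f:\R^n\to\R^k$ that has $0$ as a regular value. If $f$ can be chosen polynomial, $M$ is an \emph{algebraic complete intersection}. Here smooth means $\Cc^\infty$. Unless otherwise stated, submanifolds are smooth, non-empty, without boundary and closed as subsets. We say that a compact submanifold $M$ \emph{can be approximated} by the members of a family if every neighborhood of the inclusion in $\Cc^\infty(M,\R^n)$ contains an embedding whose image belongs to the family.

The algebraic approximation of manifolds began with Seifert's article \cite{s}. He showed that a compact submanifold with trivial normal bundle can be approximated by unions of connected components of algebraic complete intersections. The additional components appear because Weierstrass' theorem gives no control of a polynomial outside a compact set. For hypersurfaces Seifert was able to remove them \cite[Satz 4]{s}. His work leaves the following problem.

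\begin{prob}\label{p1}
To decide which compact submanifolds of $\R^n$ can be approximated by algebraic complete intersections of $\R^n$.
\end{prob}

Later work has gone in two directions:
\begin{itemize}
\item The number of equations is left free. This is the setting of the theorems of Nash \cite{n}, Tognoli \cite{t} and Akbulut and King \cite{ak1}, and of the recent refinements by Benoist \cite{be} and Banecki \cite{ba}.
\item The number of equations is kept and $M$ is required to bound a compact submanifold with trivial normal bundle, see \cite[\S2.8]{ak2}. This covers hypersurfaces and orientable submanifolds of codimension $2$. In this situation $M$ has smooth equations that are constant near infinity, and they can be approximated on the compactification $\sph^n$ of $\R^n$.
\end{itemize}

The second method applies only to boundaries of stably parallelizable manifolds. It excludes for instance every embedding of the exotic $8$-sphere \cite{km}. On the other hand, a submanifold with trivial normal bundle need not be even a smooth complete intersection (Example \ref{link}); we refer to \cite{bk,hp} for this topological side of the question. Our first result says that there is no further obstruction.

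\begin{thm}\label{main}
For a compact submanifold $M\subset\R^n$ of codimension $k$ the following conditions are equivalent:
\begin{itemize}
\item[(i)] $M$ is a smooth complete intersection.
\item[(ii)] $M$ can be approximated by algebraic complete intersections of $\R^n$.
\item[(iii)] $M$ is ambient isotopic to an algebraic complete intersection of $\R^n$.
\end{itemize}
If they hold and $\dim(M)\geq1$, the $k$ equations of each approximating set $X$ can be chosen so that they define a smooth irreducible subvariety of $\C^n$ and generate the ideal $I(X)\subset\R[x]$ of all polynomials that vanish on $X$.
\end{thm}

When $M$ is algebraic from the start, one would like not to move it at all. Let $\Rr(\R^n)$ be the ring of \emph{regular functions}, that is, quotients of polynomials whose denominator has no real zero. A nonsingular algebraic set $X$ of codimension $k$ is an algebraic complete intersection exactly when $I(X)\Rr(\R^n)$ can be generated by $k$ elements. This suggests the following variant of Problem \ref{p1}, which makes sense also in the presence of singularities.

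\begin{prob}\label{p2}
To compute by smooth means the minimal number $\mu(I)$ of generators of an ideal $I\subset\Rr(\R^n)$.
\end{prob}

On Stein spaces the analogous problem is solved by the Oka principle of Forster and Ramspott \cite{fr}. We prove a real algebraic counterpart.

\begin{thm}\label{main2}
Let $I\subset\Rr(\R^n)$ be an ideal with compact zero set. Then
$$
\mu(I)=\mu(I\Cc^\infty(\R^n)).
$$
In particular, a compact nonsingular algebraic subset of $\R^n$ is an algebraic complete intersection if and only if it is a smooth complete intersection.
\end{thm}

Both theorems follow from a version of Weierstrass' theorem that creates no new zeros. We regard maps to $\R^s$ or $\R^k$ as column vectors and use the operator norm for matrices.

\begin{thm}\label{approx}
Let $q:\R^n\to\R^s$ be a polynomial map and let $A$ be a $k\times s$ matrix of smooth functions on $\R^n$. Let $K$ be a closed ball centered at the origin such that $Aq$ has no zeros outside $\Int(K)$. Then for each $r\geq0$ and $\varepsilon>0$ there exists a $k\times s$ matrix $B$ of polynomials such that:
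\begin{itemize}
\item[(i)] $\|B-A\|_{\Cc^r(K)}<\varepsilon$.
\item[(ii)] $Bq$ has no zeros outside $\Int(K)$.
\item[(iii)] $\|B(x)q(x)\|\geq\|x\|^2$ if $\|x\|$ is large enough.
\end{itemize}
\end{thm}

We postpone its proof and deduce Theorems \ref{main} and \ref{main2}.

\begin{proof}[Proof of Theorem \ref{main}]
The implications (ii)$\Rightarrow$(iii)$\Rightarrow$(i) are clear. Suppose that $M=f^{-1}(0)$ and that $0$ is a regular value of $f$. Pick a closed ball $K$ centered at the origin with $M\subset\Int(K)$. By Theorem \ref{approx} applied to $s=1$, $q=1$ and $A=f$, there are polynomial maps $g:\R^n\to\R^k$ arbitrarily close to $f$ in $\Cc^\infty(K)$ that have no zeros outside $\Int(K)$. If $g$ is close enough to $f$, all its zeros lie in a given tubular neighborhood of $M$. By the implicit function theorem $0$ is a regular value of $g$, and $g^{-1}(0)$ is the image of a section of the normal bundle of $M$ that tends to zero in the $\Cc^\infty$ topology as $g$ tends to $f$. This proves (ii).

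Assume now $k<n$. By Theorem \ref{approx}(ii) and (iii) there exists $\delta>0$ such that $\|g(x)\|\geq\delta(1+\|x\|)$ outside $\Int(K)$. Hence the previous paragraph applies also to $g+h$ for every affine map $h:\R^n\to\R^k$ with small enough coefficients. The subscheme $X_\C:=\{g+h=0\}$ of $\C^n$ is isomorphic to the intersection of the graph $\{y=g(x)\}\subset\C^n\times\C^k$ with the affine subspace $\{y+h(x)=0\}$. The graph is smooth and irreducible of dimension $n>k$, and a general affine subspace of codimension $k$ has the form above for some complex $h$. By Bertini's theorem \cite[Thm.6.3]{j}, $X_\C$ is smooth and irreducible of dimension $n-k$ for all $h$ outside a proper algebraic subset. We choose such an $h$ real and small.

The components of $g+h$ then generate a prime ideal of $\C[x]$. The set $X:=X_\C\cap\R^n$ is a non-empty manifold of dimension $n-k$, so it is Zariski dense in $X_\C$. Thus each element of $I(X)$ lies in the ideal of $\C[x]$ generated by the components of $g+h$. Taking real parts, it lies in the ideal that they generate in $\R[x]$.
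\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
The inequality $\mu(I)\geq\mu(I\Cc^\infty(\R^n))$ is obvious. As $\Rr(\R^n)$ is a localization of $\R[x]$, the ideal $I$ is generated by the components of a polynomial map $q:\R^n\to\R^s$. Suppose that $I\Cc^\infty(\R^n)$ is generated by the components of $f:\R^n\to\R^k$. There exist matrices $A,D$ of smooth functions such that $f=Aq$ and $q=Df$. In particular $f$ and $q$ have the same zeros, which lie in the interior of a closed ball $K$ centered at the origin.

Let $B$ be given by Theorem \ref{approx}, with $\|(B-A)D\|<1$ on $K$. The components of $g:=Bq$ generate an ideal $J\subset I$ and
$$
g=f+(B-A)q=\big({\rm Id}_k+(B-A)D\big)f.
$$
The last matrix is invertible on $K$. Hence at each $a\in\Int(K)$ the components of $g$ and those of $q$ generate the same ideal of smooth germs. Taking Taylor series, they generate the same ideal of $\R[[x-a]]$. This ring is faithfully flat over the local ring $\Rr(\R^n)_{\mathfrak m_a}=\R[x]_{\mathfrak m_a}$, so $I$ and $J$ have the same localization at $a$. If $a\notin\Int(K)$, both localizations are the unit ideal because $g(a)\neq0$.

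Every maximal ideal of $\Rr(\R^n)$ is the ideal $\mathfrak m_a$ of a point: if an ideal has no zeros, the sum of the squares of a finite system of generators is a unit. We conclude $I=J$, so $\mu(I)\leq k$.

Finally, let $X$ be a compact nonsingular algebraic set of codimension $k$ and put $I:=I(X)\Rr(\R^n)$. Using local coordinates and a partition of unity one sees that $I\Cc^\infty(\R^n)$ is the ideal of all smooth functions that vanish on $X$. In the same way, if $X=f^{-1}(0)$ and $0$ is a regular value of $f$, the $k$ components of $f$ generate that ideal. Then $I$ is generated by $k$ polynomials. Their zero set is $X$ and their differentials are independent along $X$.
\end{proof}

Behind Theorem \ref{approx} there is a homotopy invariant. If a continuous map $f:\R^n\to\R^k$ has compact zero set, the homotopy class of
$$
\sph^{n-1}\to\sph^{k-1},\ z\mapsto\frac{f(Tz)}{\|f(Tz)\|}
$$
is the same for all $T$ such that $f^{-1}(0)\subset\{\|x\|<T\}$. We denote it by $c(f)$ and call it the \emph{class at infinity} of $f$. A close approximation of $f$ on a large ball that has no zeros outside the ball must have the same class at infinity. Thus we need to know that polynomial maps realize all the classes.

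\begin{thm}\label{classes}
Let $n,k\geq1$ and let $\alpha$ be a homotopy class of maps $\sph^{n-1}\to\sph^{k-1}$. Then there exists a polynomial map $g:\R^n\to\R^k$ with compact zero set such that $c(g)=\alpha$.
\end{thm}

This should be compared with two classical results. Baum \cite{bau} represented each stable class by a quadratic map that has no zeros on the unit sphere, with no condition away from it. Wood \cite{w} proved that every polynomial map $\sph^m\to\sph^\ell$ is constant if $m\geq2\ell$. Theorem \ref{classes} holds for all classes, stable or not, and it can be sharpened as follows.

\begin{cor}\label{proper}
The map $g$ in Theorem \ref{classes} can be chosen proper and such that $g^{-1}(0)=\{0\}$. In particular, every proper continuous map $\R^n\to\R^k$ is properly homotopic to a polynomial map.
\end{cor}

\subsection*{Structure of the article}
Section \ref{s2} contains the proof of Theorem \ref{classes}, whose main external ingredient is an approximation theorem of Akbulut and King. In Section \ref{s3} we deduce Theorem \ref{approx} and Corollary \ref{proper}, and we list dimensions in which the triviality of the normal bundle is the only condition to be checked. Appendix \ref{s4} presents a non-compact nonsingular algebraic surface that is a smooth complete intersection but not an algebraic one.

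\section{Classes at infinity of polynomial maps}\label{s2}

A class at infinity in $\R^n$ is encoded by a framed submanifold of $\R^{n-1}$, so one variable is left over. We cut out this submanifold by polynomials that induce its framing, and we use the last variable to discard their unwanted zeros.

\subsection{Nonsingular points of algebraic sets}
Let $V\subset\R^m$ be an algebraic set of dimension $d$. We denote by $\Reg(V)$ the set of points $a\in V$ at which the local ring $(\R[x]/I(V))_{\mathfrak m_a}$ is regular of dimension $d$. It is a $d$-dimensional manifold, whose tangent space at $a$ is the common kernel of the differentials at $a$ of the elements of $I(V)$. The difference $V\setminus\Reg(V)$ is an algebraic set \cite[\S3.3]{bcr}. We will use the following result \cite[Thm.A]{ak1}.

\begin{thm}[Akbulut--King]\label{akt}
Every compact submanifold of $\R^m$ can be carried by an arbitrarily small isotopy onto $\Reg(V)$ for some algebraic set $V\subset\R^m$.
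\end{thm}

\subsection{Equations of a framed submanifold}
A \emph{framing} of a submanifold $M$ of codimension $\ell$ is a smooth frame $\nu=(\nu_1,\ldots,\nu_\ell)$ of its normal bundle. A map $p$ to $\R^\ell$ that vanishes on $M$ and has rank $\ell$ along $M$ \emph{induces} the framing that $dp$ sends to the canonical basis.

\begin{lem}\label{eqs}
Let $V\subset\R^m$ be an algebraic set of codimension $\ell\geq1$ such that $M:=\Reg(V)$ is compact, and let $\nu$ be a framing of $M$. Then there exist a polynomial map $p:\R^m\to\R^\ell$ and a polynomial $u\in\R[x]$ such that:
\begin{itemize}
\item[(i)] $p$ vanishes on $M$, has rank $\ell$ along $M$ and induces a framing homotopic to $\nu$.
\item[(ii)] $u>0$ on $M$ and $u=0$ on $p^{-1}(0)\setminus M$.
\end{itemize}
\end{lem}
\begin{proof}
Let $q:\R^m\to\R^s$ be a polynomial map whose components generate $I(V)$. For $a\in M$ let $N(a)$ be the $s\times\ell$ matrix with columns $dq_a(\nu_1),\ldots,dq_a(\nu_\ell)$. It has rank $\ell$, so $(N^{\sf t}N)^{-1}N^{\sf t}$ is a continuous left inverse of $N$ on the compact set $M$. Approximating it, we find an $\ell\times s$ matrix $E$ of polynomials such that $\|EN-{\rm Id}_\ell\|<1$ on $M$.

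Define $p:=Eq$. Its components belong to $I(V)$, and $dp_a=E(a)\,dq_a$ for $a\in M$. The matrix of $dp_a$ in the frame $\nu$ is $E(a)N(a)$, and the segment that joins it to ${\rm Id}_\ell$ consists of invertible matrices. This proves (i).

Let $(p)\subset\R[x]$ be the ideal generated by the components of $p$. Fix $a\in M$ and write $\mathcal O:=\R[x]_{\mathfrak m_a}$. As $dp_a$ has rank $\ell$, the ring $\mathcal O/(p)\mathcal O$ is regular of dimension $m-\ell$, so it is a domain. Its quotient $\mathcal O/I(V)\mathcal O$ has the same dimension. Therefore $(p)\mathcal O=I(V)\mathcal O$, and there exists $v_a\in\R[x]$ such that
$$
v_a(a)\neq0\quad\text{and}\quad v_aI(V)\subset(p).
$$
The inclusion shows that $v_a$ vanishes on $p^{-1}(0)\setminus V$.

By compactness there are $a_1,\ldots,a_j\in M$ such that $v_{a_1},\ldots,v_{a_j}$ have no common zero on $M$. Let $b\in\R[x]$ be a polynomial whose zero set is $V\setminus M$. Then
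$$
u:=b^2(v_{a_1}^2+\cdots+v_{a_j}^2)
$$
is positive on $M$ and vanishes on both $p^{-1}(0)\setminus V$ and $V\setminus M$. This proves (ii).
\end{proof}

\subsection{Proof of Theorem \ref{classes}}
If $\alpha$ contains a constant map, we take $g$ constant. If $k=1$, the only other classes occur for $n=1$, and they are realized by $g(x)=\pm x$. If $n<k$, every class contains a constant map. We assume from now on that $n\geq k\geq2$ and that $\alpha$ contains no constant map. Write $m:=n-1$ and $\ell:=k-1$, and denote the points of $\R^n=\R^m\times\R$ by $(x,t)$.

\smallskip
\noindent{\em Step 1. The Pontryagin manifold.}
Let $y_0:=(0,\ldots,0,1)\in\sph^\ell$ and consider the chart
$$
w:\sph^\ell\cap\{y_k>0\}\to\R^\ell,\ y\mapsto\Big(\frac{y_1}{y_k},\ldots,\frac{y_\ell}{y_k}\Big).
$$
If $y_0$ is a regular value of a smooth map $\gamma:\sph^m\to\sph^\ell$, the \emph{Pontryagin manifold} of $\gamma$ is $\gamma^{-1}(y_0)$ with the framing induced by $w\circ\gamma$. Two maps whose Pontryagin manifolds are framed cobordant are homotopic \cite[\S7]{m}. This applies in particular when the manifolds differ by an isotopy and a homotopy of framings.

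Choose such a map $\gamma$ in the class $\alpha$ and let $(M,\nu)$ be its Pontryagin manifold. The set $M$ is non-empty because $\gamma$ is not null-homotopic, and $M\neq\sph^m$ because $\ell\geq1$. After composing $\gamma$ with a diffeomorphism isotopic to the identity, $M$ lies in the hemisphere $\sph^m\cap\{t>0\}$. We identify this hemisphere with the open unit ball of $\R^m$ by means of $(x,t)\mapsto x$. By Theorem \ref{akt}, after a further isotopy inside the ball, $M=\Reg(V)$ for an algebraic set $V\subset\R^m$.

\smallskip
\noindent{\em Step 2. The polynomial map.}
Let $p$ and $u$ be given by Lemma \ref{eqs} and define
\begin{equation}\label{g}
g:\R^m\times\R\to\R^\ell\times\R,\ (x,t)\mapsto(p(x),\,tu(x)-1).
\end{equation}
If $p(x)=0$ and $tu(x)\geq1$, then $u(x)\neq0$. Hence $x\in M$ and $u(x)>0$. It follows that
\begin{align}
g^{-1}(0)&=\{(x,t):\ x\in M,\ t=1/u(x)\},\label{zero}\\
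g^{-1}(\{0\}\times(0,+\infty))&=\{(x,t):\ x\in M,\ t>1/u(x)\}.\label{ray}
\end{align}
By \eqref{zero} the zero set of $g$ is compact.

\smallskip
\noindent{\em Step 3. The class at infinity.}
Fix $T>1$ such that $\|x\|^2+u(x)^{-2}<T^2$ for all $x\in M$. By \eqref{zero} the class $c(g)$ is represented by
$$
\gamma_T:\sph^m\to\sph^\ell,\ z\mapsto\frac{g(Tz)}{\|g(Tz)\|}.
$$
By \eqref{ray} the set $\gamma_T^{-1}(y_0)$ lies in the hemisphere $\{t>0\}$, and under our identification it equals $T^{-1}M$. For $\xi$ in the unit ball close to $T^{-1}M$ we have
$$
(w\circ\gamma_T)(\xi)=\frac{p(T\xi)}{T\sqrt{1-\|\xi\|^2}\,u(T\xi)-1},
$$
and the denominator is positive. Thus at each $\xi\in T^{-1}M$ the differential of $w\circ\gamma_T$ is a positive multiple of $dp_{T\xi}$.

Consequently $y_0$ is a regular value of $\gamma_T$. Up to a positive rescaling of the framing, its Pontryagin manifold is the image under the homothety of ratio $T^{-1}$ of the manifold $M$ framed by $p$. The homotheties of ratio between $T^{-1}$ and $1$ provide an isotopy inside the unit ball, and the framing induced by $p$ is homotopic to $\nu$. Therefore $\gamma_T$ is homotopic to $\gamma$, that is, $c(g)=\alpha$.
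\qed

\begin{remark}
(1) The equation $tu=1$ is Rabinowitsch's device for turning a Zariski open set into a closed one. It is the standard way to pass from Theorem \ref{akt} to nonsingular algebraic subsets of $\R^{m+1}$, as in \cite{ak1}. What matters above is \eqref{ray}: the unwanted zeros of $p$ contribute nothing to the preimage of a whole half-line. For this reason we recover $\alpha$ itself and not only its suspension.

(2) Homogeneous maps are not enough for Theorem \ref{classes}. A homogeneous polynomial map $\R^3\to\R^3$ without non-trivial zeros induces an odd or an even self-map of $\sph^2$. Its degree is odd in the first case and zero in the second.
\end{remark}

\section{Polynomial approximation without new zeros}\label{s3}

Throughout this section $\varrho:=1+\|x\|^2$. Multiplying by a power of $\varrho$ changes neither the zeros of a map nor its class at infinity, and it provides any polynomial growth we may need.

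\begin{lem}\label{growth}
Let $g:\R^n\to\R^k$ be a map with regular components and compact zero set, and let $P\in\R[x]$. Then there exists an integer $e\geq0$ such that $\varrho^e\|g\|\geq|P|$ outside a compact set.
\end{lem}
\begin{proof}
The function $T\mapsto\max\{|P(x)|/\|g(x)\|:\ \|x\|=T\}$ is well defined and semialgebraic for large $T$. Hence it is eventually bounded by a power of $T$ \cite[Prop.2.6.1]{bcr}.
\end{proof}

\subsection{Proof of Theorem \ref{approx}}
Write $f:=Aq$ and observe that $q$ has no zeros outside $\Int(K)$. We first make $A$ polynomial near infinity. After that, approximation on the sphere becomes available.

\smallskip
\noindent{\em Step 1. A model at infinity.}
By Theorem \ref{classes} there exists a polynomial map $h:\R^n\to\R^k$ with compact zero set and $c(h)=c(f)$. For an integer $e\geq0$ put
$$
A_0:=\varrho^e\,h\,q^{\sf t}\quad\text{and}\quad g_0:=A_0q=\varrho^e\|q\|^2h.
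$$
Then $g_0$ has compact zero set and $c(g_0)=c(f)$. By Lemma \ref{growth}, applied to $\|q\|^2h$ and $P=1+\|q\|^2$, we can fix $e$ so that $\|g_0\|\geq\|q\|$ outside a compact set.

\smallskip
\noindent{\em Step 2. Gluing.}
Pick $T>0$ such that $K$ and $g_0^{-1}(0)$ lie in $\{\|x\|<T\}$. As $c(g_0)=c(f)$, there exists a smooth map $f_1:\R^n\to\R^k$ that coincides with $f$ on $\{\|x\|\leq T\}$, coincides with $g_0$ on $\{\|x\|\geq2T\}$ and has no zeros in between. Let $\chi$ be a smooth function that equals $1$ on a neighborhood of $K$ and has support in $\{\|x\|<T\}$. The matrix
$$
A_1:=\chi A+(1-\chi)\frac{f_1q^{\sf t}}{\|q\|^2}
$$
is smooth on $\R^n$. It coincides with $A$ near $K$ and with $A_0$ on $\{\|x\|\geq2T\}$, and
$$
A_1q=\chi f+(1-\chi)f_1=f_1.
$$
The function $\|f_1\|/\|q\|$ is continuous and positive on $\R^n\setminus\Int(K)$, and it is at least $1$ outside a compact set. Hence there exists $\kappa>0$ such that
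\begin{equation}\label{kappa}
\|f_1\|\geq\kappa\|q\|\quad\text{on }\R^n\setminus\Int(K).
\end{equation}

\smallskip
\noindent{\em Step 3. Approximation on the sphere.}
Let $\sigma:\R^n\to\sph^n\subset\R^{n+1}$ be the inverse of the stereographic projection. Its components are polynomials divided by $\varrho$. As $A_1-A_0$ has compact support, it equals $\Phi\circ\sigma$ for a matrix $\Phi$ of smooth functions on $\sph^n$. We approximate $\Phi$ in $\Cc^r(\sph^n)$ by a matrix of polynomials in $n+1$ variables and compose with $\sigma$. In this way we obtain a matrix $C$ and an integer $N\geq0$ such that $\varrho^NC$ is polynomial and $A_2:=A_0+C$ satisfies
$$
\|A_2-A_1\|\leq\frac{\kappa}{2}\ \text{ on }\R^n\qquad\text{and}\qquad\|A_2-A\|_{\Cc^r(K)}<\varepsilon.
$$
By \eqref{kappa} we have outside $\Int(K)$
$$
\|A_2q-f_1\|\leq\frac{\kappa}{2}\|q\|\leq\frac12\|f_1\|.
$$
Thus $A_2q$ has no zeros outside $\Int(K)$.

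\smallskip
\noindent{\em Step 4. Removal of the denominator.}
By Lemma \ref{growth} there exists $e'$ such that $\varrho^{e'}\|A_2q\|\geq\varrho^2$ outside a compact set. For a polynomial $v$ and a real number $\eta>0$ define
$$
\lambda:=\varrho^N(v^2+\eta\varrho^{e'})\quad\text{and}\quad B:=\lambda A_2.
$$
The entries of $B$ are polynomials. As $\lambda>0$ on $\R^n$, condition (ii) holds. Outside a compact set $\|Bq\|\geq\eta\varrho^2$, which gives (iii). Finally, $\lambda$ tends to $1$ in $\Cc^r(K)$ as $v$ tends to $\varrho^{-N/2}$ in $\Cc^r(K)$ and $\eta$ tends to $0$. So (i) holds for suitable $v$ and $\eta$.
\qed

\subsection{Proper maps with a single zero}
We move the class from infinity to the origin by an inversion, and then remove all the other zeros.

\begin{proof}[Proof of Corollary \ref{proper}]
Let $h$ be a polynomial map with compact zero set and $c(h)=\alpha$. For an integer $j>\deg(h)$ the map
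$$
P(x):=\|x\|^{2j}h\Big(\frac{x}{\|x\|^2}\Big)
$$
is polynomial and vanishes at the origin. If $\delta>0$ is small, $P$ has no other zero in $\{\|x\|\leq\delta\}$, and $P/\|P\|$ represents $\alpha$ on each sphere of radius at most $\delta$ centered at the origin. By \L ojasiewicz's inequality \cite[Cor.2.6.7]{bcr} there exists $e\geq1$ such that $\|x\|^{2e}\leq\|P(x)\|$ near the origin.

Choose a smooth function $\theta:(0,+\infty)\to(0,\delta]$ with $\theta(\tau)=\tau$ for small $\tau$. Define
$$
f(x):=P\Big(\theta(\|x\|)\frac{x}{\|x\|}\Big),\quad f(0):=0,\qquad q:=(P,\|x\|^{2e}):\R^n\to\R^{k+1}.
$$
The map $f$ is smooth, coincides with $P$ near the origin and has $c(f)=\alpha$. Both $f$ and $q$ vanish only at the origin. By the choice of $e$ there exists $L>0$ such that $\|q\|\leq L\|f\|$ on the closed unit ball $K$.

Let $\chi$ be a smooth function that equals $1$ near the origin and is supported where $f=P$. Then $f=Aq$ for the smooth matrix
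$$
A:=\chi\cdot({\rm Id}_k\ \ 0)+(1-\chi)\frac{fq^{\sf t}}{\|q\|^2}.
$$
Let $B$ be given by Theorem \ref{approx} with $r=0$ and $\varepsilon=1/(2L)$, and put $g:=Bq$. This map is proper, has no zeros outside $\Int(K)$ and satisfies $\|g-f\|\leq\frac12\|f\|$ on $K$. Hence $g^{-1}(0)=\{0\}$, and comparing $f$ and $g$ on the unit sphere we get $c(g)=\alpha$.

For the last assertion, recall that two proper maps $\R^n\to\R^k$ are properly homotopic if and only if they have the same class at infinity \cite[Cor.1.2]{r}.
\end{proof}

\subsection{Submanifolds with trivial normal bundle}
In many dimensions the hypothesis of Theorem \ref{main} reduces to that of Seifert. The following topological criteria are known, see \cite{bk,hp}. We include their short proofs.

\begin{lem}\label{smooth}
Let $M\subset\R^n$ be a submanifold of dimension $d$ and codimension $k$ with trivial normal bundle.
\begin{itemize}
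\item[(i)] $M\times\{0\}$ is a smooth complete intersection of $\R^{n+1}$.
\item[(ii)] If $M$ is compact and $n\geq2d+2$, then $M$ is a smooth complete intersection of $\R^n$.
\item[(iii)] If $k\in\{1,2,4,8\}$, then $M$ is a smooth complete intersection of $\R^n$.
\end{itemize}
\end{lem}
\begin{proof}
(i) There exist a smooth map $p:\R^n\to\R^k$ of rank $k$ along $M$ and an open neighborhood $U$ of $M$ with $p^{-1}(0)\cap U=M$. Let $u$ be a smooth function supported in $U$ that equals $1$ near $M$. The map $(x,t)\mapsto(p(x),(t+1)u(x)-1)$ has zero set $M\times\{0\}$ and rank $k+1$ along it.

(ii) A general linear projection embeds $M$ as a submanifold $M'\subset\R^{n-1}$. As $M$ is the graph of a smooth function on $M'$, a diffeomorphism of $\R^n$ carries $M$ onto $M'\times\{0\}$. The normal bundle of $M'$ in $\R^{n-1}$ is stably trivial and has rank greater than $d$, so it is trivial. Now apply (i).

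(iii) Pontryagin's construction provides a smooth map $\varphi:\R^n\to\sph^k$ such that $(0,-1)\in\R^k\times\R$ is a regular value with preimage $M$. As $\R^n$ is contractible, $\varphi$ lifts to a smooth map $(f_1,f_2):\R^n\to\sph^{2k-1}\subset\R^k\times\R^k$ through the Hopf fibration $(a,b)\mapsto(2a\bar b,\|a\|^2-\|b\|^2)$. The lift is transverse to the fiber over $(0,-1)$, which is $\{a=0\}$. Thus $M=f_1^{-1}(0)$ and $0$ is a regular value of $f_1$.
\end{proof}

Combining this with Theorems \ref{main} and \ref{main2} we obtain:

\begin{cor}
Let $M\subset\R^n$ be a compact submanifold of dimension $d$ with trivial normal bundle. Assume that $n\geq2d+2$ or $n-d\in\{1,2,4,8\}$. Then $M$ can be approximated by algebraic complete intersections of $\R^n$. If $M$ is a nonsingular algebraic set, it is itself an algebraic complete intersection.
\end{cor}

Some restriction on the dimensions is needed, as a standard linking argument shows.

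\begin{example}\label{link}
Consider in $\R^5$ the spheres
\begin{align*}
M_1&:=\{x_1^2+x_2^2+x_3^2=1,\ x_4=x_5=0\},\\
M_2&:=\{(x_3-1)^2+x_4^2+x_5^2=1,\ x_1=x_2=0\}.
\end{align*}
They are disjoint with linking number $\pm1$, and $M:=M_1\cup M_2$ has trivial normal bundle. Suppose that $M=f^{-1}(0)$ for a smooth map $f:\R^5\to\R^3$ with regular value $0$. The group $H_2(\R^5\setminus M)$ is freely generated by two meridian spheres, and $f/\|f\|$ has degree $\pm1$ on each of them.

Push $M_1$ slightly along the first vector of the framing induced by $f$, and call the result $M_1'$. The map $f/\|f\|$ is almost constant on $M_1'$, so it has degree $0$ there. As $\pi_2({\rm GL}_3(\R))=0$, the normal field we used is homotopic to the constant field $\partial/\partial x_5$. Hence $M_1'$ has linking number $0$ with $M_1$ and $\pm1$ with $M_2$. So $f/\|f\|$ has degree $\pm1$ on $M_1'$, which is a contradiction.
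\end{example}

Our method leaves open the non-compact version of Problem \ref{p1}, which was studied for hypersurfaces by Calcut and King \cite{ck}.

\begin{quest}
Let $K\subset\R^n$ be a closed ball and let $f:K\to\R^k$ be a smooth map such that $0$ is a regular value of $f$ and of $f|_{\partial K}$. Is there a diffeomorphism $\Int(K)\to\R^n$ that maps $f^{-1}(0)\cap\Int(K)$ onto an algebraic complete intersection?
\end{quest}

\appendix
\section{A non-compact surface}\label{s4}
\renewcommand\thesubsection{\thesection.\arabic{subsection}}

We show that compactness cannot be dropped from Theorem \ref{main2}. The quartic form
$$
F:=y^2z^2-x^2(x^2+z^2)
$$
is irreducible, because $1+x^2$ is not a square in $\R(x)$. Let $Z\subset\R\PP^2$ be its zero set and put $U:=\R\PP^2\setminus Z$. Assigning to each line of $\R^3$ the orthogonal projection onto it, we identify $\R\PP^2$ biregularly with a nonsingular algebraic subset of $\R^9$. The graph of $(x^2+y^2+z^2)^2/F$ over $U$ is then a nonsingular algebraic surface $Y\subset\R^{10}$ that is biregularly isomorphic to $U$. Define $X:=Y\times\{0\}\subset\R^{11}$.

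\subsection{Smooth equations}
We claim: \emph{$X$ is a smooth complete intersection}.

\begin{proof}
The curve $Z$ contains the loop formed by the point $(0:1:0)$ and the points $(\tau:\tau\sqrt{1+\tau^2}:1)$ for $\tau\in\R$. This loop lifts to a path in $\sph^2$ from $(0,-1,0)$ to $(0,1,0)$, so it is not contractible. Two non-contractible loops of $\R\PP^2$ always meet. Hence each loop in $U$ is contractible in $\R\PP^2$, and $U$ is orientable.

As $U$ has no compact component, it has the homotopy type of a $1$-dimensional complex. The normal bundle of $Y$ in $\R^{10}$ is orientable, so it is trivial. The claim follows from Lemma \ref{smooth}(i).
\end{proof}

\subsection{Polynomial equations}
We claim: \emph{$X$ is not an algebraic complete intersection}.

\begin{proof}
Suppose that $X$ is the zero set of polynomials $g_1,\ldots,g_9$ whose gradients are independent along $X$. The $2$-form $(v_1,v_2)\mapsto\det(\nabla g_1,\ldots,\nabla g_9,v_1,v_2)$ has polynomial coefficients, and its restriction to $X$ vanishes nowhere. It defines a rational $2$-form on the projective plane that is regular and non-zero at each point of $U$. Write this form as
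$$
\frac{G}{H}\,(x\,dy\wedge dz+y\,dz\wedge dx+z\,dx\wedge dy),
$$
where $G,H\in\R[x,y,z]$ are relatively prime forms and $\deg(H)=\deg(G)+3$. The local rings of the plane are factorial, so neither $G$ nor $H$ has a zero in $U$.

The product $GH$ has odd degree, so it has an irreducible factor $G_1$ of odd degree. This factor vanishes at some point of each real line. Hence it has infinitely many zeros in $\R\PP^2$, and all of them lie in $Z$. By B\'ezout's theorem $G_1$ divides $F$, which is impossible because $F$ is irreducible of degree $4$.
\end{proof}

Thus the ideal $I:=I(X)\Rr(\R^{11})$ satisfies $\mu(I)>9=\mu(I\Cc^\infty(\R^{11}))$.

\end{document}
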